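\documentclass[12pt,reqno]{amsart}

\usepackage{fullpage}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\hypersetup{colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\IM}{\mathrm{IM}}
\newcommand{\Nik}{\mathrm{Nikodym}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Large point-line matchings from Behrend sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For prime $q$, Hunter, Pohoata, Verstra\"ete and Zhang constructed induced point-line matchings of size $q^{1.233}$ in $\F_q^2$ and of size $q^{d-O(1/\log d)}$ in $\F_q^d$. We give a one-page proof of the stronger bound $q^{d-2^{1-d}-o(1)}$, for every $d\ge2$ and every prime $q$. The point set is a product of intervals and a Behrend set, and the proof uses only digit expansions and the pigeonhole principle.

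In the plane, the exponent $3/2$ is optimal. For $d\ge3$, the bound disproves a conjecture of Chao and Yu. The same construction gives small Nikodym sets, large minimal blocking sets, and configurations for the minimal distance problem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Induced matchings in the plane}

Let $d\ge 2$ and let $q$ be a prime power. An affine line $\ell$ is \emph{tangent} to a set $P\subset\F_q^d$ at a point $p$ if $\ell\cap P=\{p\}$.

\begin{definition}
We write $\IM(d,q)$ for the largest size of a set $P\subset\F_q^d$ that has a tangent at each of its points.
\end{definition}

These sets are exactly the point sets of induced matchings in the point-line incidence graph of $\F_q^d$. Vinh's incidence theorem \cite{Vinh} gives $\IM(2,q)\le q^{3/2}+q$, and Hermitian unitals attain this order when $q$ is a square. For prime $q$, the first polynomial improvements on the trivial bound $\IM(d,q)\ge q^{d-1}$ are the main results of Hunter, Pohoata, Verstra\"ete and Zhang \cite[Theorems 1.2 and 1.6]{HPVZ}:\footnote{The notation $f\gg g$, or $g\ll f$, means $f\ge cg$ for a constant $c>0$ that depends only on the parameters shown as subscripts.}
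\begin{align}
\IM(2,q)&\gg q^{1.2334},\label{eq:old2}\\
\IM(d,q)&\gg_d q^{d-\eps_d},\qquad\text{where }\eps_d\ll(\log d)^{-1}.\label{eq:oldd}
\end{align}
The purpose of this paper is to prove both by a simpler argument.

The proof of \eqref{eq:old2} in \cite{HPVZ} follows Sz\H{o}nyi \cite{Szonyi} in placing points on parabolas. The parabolas are indexed by a set of integers with no square difference, which comes from Ruzsa's construction \cite{Ruzsa} and a special set of residues modulo $205$ \cite{BG,Lewko}. Substituting the recent sets of Krachun \cite{Krachun} raises the exponent to $1.2527$. Pohoata \cite{Pohoata} indexed the parabolas by trace-zero integers of a totally real number field instead. For each prime $r\ge5$, he obtained $\IM(2,q)\gg_r q^{3/2-2/(r-1)}$ for primes $q\equiv\pm1\pmod r$.

Our proof needs neither square-difference-free sets nor number fields, and it applies to all primes.

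\begin{theorem}\label{thm:plane}
For every integer $n\ge4$ and every prime $q$,
\[
\IM(2,q)\gg_n q^{3/2-2/n}.
\]
\end{theorem}

The choice $n=8$ gives the exponent $5/4$, and hence \eqref{eq:old2}.

\subsection{Higher dimensions and prime powers}

The proof of \eqref{eq:oldd} in \cite{HPVZ}, the only one we know of, is considerably harder than that of \eqref{eq:old2}. It combines sets with no $k$th power difference, a polynomial in $k^{O(1)}$ variables, and a recursive choice of directions that relies on Vinogradov's bound for Waring's problem. Our planar argument extends to all dimensions with little change.

\begin{theorem}\label{thm:main}
For every $d\ge2$, every $\eps>0$ and every prime $q$,
\[
\IM(d,q)\gg_{d,\eps}q^{d-2^{1-d}-\eps}.
\]
\end{theorem}

In particular, \eqref{eq:oldd} holds with $\eps_d=2^{2-d}$. Chao and Yu \cite[Conjecture 1.1]{CY} conjectured, in the language of weak Nikodym sets, that $\IM(d,q)\ll_d q^{d-1/d}$ for $d\ge3$. Since $2^{1-d}<1/d$ in this range, their conjecture fails in every such dimension.

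Choosing a basis over the prime field gives the following extension.

\begin{theorem}\label{thm:power}
For every $d\ge2$, every $\eps>0$ and every $q=p^s$ with $p$ prime,
\[
\IM(d,q)\gg_{d,\eps}(8s)^{-s}\,q^{d-2^{1-d}-\eps}.
\]
\end{theorem}

As $(8s)^{-s}\gg s^{-2s}=q^{-2\log s/\log p}$, this contains \cite[Corollary 1.7 and Theorem 1.9]{HPVZ}. For $d\ge3$ it also contains \cite[Theorem 1.8]{HPVZ}.

\subsection{Nikodym sets and minimal blocking sets}

A set $N\subset\F_q^d$ is a \emph{Nikodym set} if each $w\in\F_q^d$ lies on a line $\ell$ with $\ell\setminus\{w\}\subset N$. Let $\Nik(d,q)$ be the least size of such a set. A \emph{blocking set} in the projective plane $\PG(2,q)$ is a set of points meeting all lines. Let $B(2,q)$ be the largest size of a blocking set that is minimal under inclusion.

In \cite{HPVZ}, matchings are turned into Nikodym sets by adding a dimension, or by projecting from a high dimension to the plane. Our point sets are Cartesian products, which makes both steps unnecessary.

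\begin{corollary}\label{cor:nik}
For $d$, $\eps$ and $q=p^s$ as in Theorem~\ref{thm:power},
\[
q^d-\Nik(d,q)\gg_{d,\eps}(8s)^{-s}q^{d-2^{1-d}-\eps}
\qquad\text{and}\qquad
B(2,q)\gg_\eps(8s)^{-s}q^{3/2-\eps}.
\]
\end{corollary}

For planes of prime order, this replaces the exponent $1+c$ of \cite[Theorems 1.11 and 1.13]{HPVZ} by $3/2-\eps$. The value $3/2$ is optimal in both problems, by \cite{Vinh} and \cite{BT}.

\subsection{The minimal distance problem}

The construction also works over the reals. Let $d_\infty$ denote distance in the supremum norm.

\begin{theorem}\label{thm:real}
Let $d\ge2$, $\eps>0$ and $0<\delta<1$. There are $m\gg_{d,\eps}(1/\delta)^{d-2^{1-d}-\eps}$ points $p_1,\dots,p_m\in[0,1]^d$ and lines $\ell_i\ni p_i$ such that $d_\infty(p_i,\ell_j)\ge\delta$ whenever $i\ne j$.
\end{theorem}

The case $d=2$ is the main theorem of Pohoata \cite{Pohoata}, which matches the upper bound of Cohen, Pohoata and Zakharov \cite{CPZ}. In higher dimensions, Theorem~\ref{thm:real} improves \cite[Corollary 1.17]{HPVZ}.

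\medskip
\noindent{\bf Organization.} Section~\ref{sec:plane} proves Theorem~\ref{thm:plane}, and Section~\ref{sec:high} proves Theorem~\ref{thm:main}. Each can be read without the other, and no outside result is used in either. Sections~\ref{sec:power}--\ref{sec:real} treat prime powers and the applications.

\medskip
\noindent{\bf Notation.} For $\alpha\in\R$, let $\{\alpha\}$ be its fractional part and $\|\alpha\|$ its distance to $\Z$. For $t=(t_0,\dots,t_{n-1})\in\Z^n$, let $|t|$ be its Euclidean length and let $|t|_1=\sum_i|t_i|$. Once an integer base $b\ge2$ is fixed, we put
\[
\phi(t):=t_0+t_1b+\dots+t_{n-1}b^{n-1}.
\]
The map $\phi$ is additive. If $b^n\le q$, it is injective modulo $q$ on $\{0,\dots,b-1\}^n$.

\section{Behrend sets and reversed digits}\label{sec:plane}

We look for a matching on a product $I\times Y\subset\F_q^2$, where $I$ is an interval of length $q/b$. Each $y\in Y$ then needs a multiplier $v$ such that $v(y-y')$ is far from $0$ modulo $q$ for all other $y'\in Y$. Suppose that the base-$b$ digits of $v/q$ are those of $y$ in reverse order. Then the leading term of $v(y-y')/q$ modulo $1$ is an inner product of digit vectors, and this is positive if the digit vectors of $Y$ lie on a sphere.

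\medskip
\noindent{\bf Where the ideas come from.} Integers whose digit vectors lie on a sphere were introduced by Behrend \cite{Behrend}, and Ruzsa and Szemer\'edi \cite{RS} used them to build graphs with many large induced matchings. Digit reversal is familiar from the van der Corput sequence \cite{vdC}. Identity \eqref{eq:sphere} below plays the role of the tangency identity for parabolas in \cite{Szonyi,HPVZ}. The closest precedent is \cite{Pohoata}, where tangency is also forced by a positive definite form in many variables, at the cost of one equation. There the form is the trace form of a number field. Digit reversal lets us use the standard inner product, modulo any prime.

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
We may assume that $q$ is large in terms of $n$. Let $M$ be the largest integer for which $b:=4nM^2$ satisfies $b^n\le q$, so that $M\gg_n q^{1/(2n)}$. The function $|z|^2$ takes at most $nM^2$ values on $\{0,\dots,M-1\}^n$, so it is constant on a subset $S$ with $|S|\ge M^{n-2}/n$. For $z,z'\in S$ we then have
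\begin{equation}\label{eq:sphere}
2\langle z,z-z'\rangle=|z-z'|^2.
\end{equation}
Let $I$ be the set of integers in $[0,q/b)$, and put $P:=I\times\phi(S)\subset\F_q^2$. Then
\[
|P|\ge\frac qb\cdot\frac{M^{n-2}}n=\frac{qM^{n-4}}{4n^2}\gg_n q^{3/2-2/n}.
\]

Fix $(x,\phi(z))\in P$. Since $1/q\le b^{-n}$, there is an integer $v$ such that the first $n$ base-$b$ digits of $v/q$ after the point are $4z_0,\dots,4z_{n-1}$. Multiplication by $b^i$ shifts the digits, so
\begin{equation}\label{eq:shift}
\frac{vb^i}q\equiv\frac{4z_i+e_i}b\pmod1,\qquad\text{with }0\le e_i<1\quad(0\le i<n).
\end{equation}
We show that the line through $(x,\phi(z))$ with direction $(v,1)$ is tangent to $P$.

Suppose that it contains another point $(x',\phi(z'))$ of $P$. Then $t:=z-z'$ is nonzero and $x-x'\equiv v\phi(t)\pmod q$. By \eqref{eq:shift} and \eqref{eq:sphere},
\[
\frac{x-x'}q\equiv\frac{4\langle z,t\rangle+\langle e,t\rangle}b=\frac{2|t|^2+\langle e,t\rangle}b\pmod1.
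\]
Since $t$ has integer entries, $|\langle e,t\rangle|\le|t|_1\le|t|^2$. The last numerator therefore lies between $|t|^2\ge1$ and $3|t|^2\le3nM^2\le b-1$. Hence $\|(x-x')/q\|\ge1/b$, which is impossible for $x,x'\in I$.
\end{proof}

\section{One scale for each dimension}\label{sec:high}

In the plane we needed digits smaller than $\sqrt b$, so that $|t|^2/b$ would not wrap around modulo $1$. A direction $(v_1,\dots,v_{d-1},1)$ offers $d-1$ multipliers, and each can be responsible for its own range of $|t|$. The first handles $|t|$ up to about $b^{1/2}$, the second continues to $b^{3/4}$, the third to $b^{7/8}$, and so on.

We first state the digit reversal step for an arbitrary linear form.

\begin{lemma}\label{lem:digits}
Let $n\ge1$, $b\ge2$ and $q\ge b^n$ be integers. For every $\xi\in\R^n$ there is an integer $0\le v<q$ such that
\[
\Bigl\|\frac{v\phi(t)}q-\langle\xi,t\rangle\Bigr\|\le\frac{|t|_1}b\qquad\text{for all }t\in\Z^n.
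\]
\end{lemma}

\begin{proof}
Let $a_i=\lfloor b\{\xi_i\}\rfloor$. The numbers with base-$b$ expansion beginning $0.a_0a_1\ldots a_{n-1}$ form a half-open subinterval of $[0,1)$ of length $b^{-n}\ge1/q$. Let $v/q$ be the first multiple of $1/q$ in it. Then $\{vb^i/q\}$ and $\{\xi_i\}$ both have first digit $a_i$, so $\|vb^i/q-\xi_i\|\le1/b$. Now multiply by $t_i$ and sum over $i$.
\end{proof}

Next we find linear forms that exceed this error by a factor of two.

\begin{lemma}\label{lem:sphere}
Let $n\ge1$ and $b,d\ge2$ be integers, and put $\eta=2^{1-d}$. There are real numbers $\lambda_1,\dots,\lambda_{d-1}$ and a set $S\subset\{0,\dots,b-1\}^n$ with $|S|\ge(4n)^{-n}b^{(1-\eta)n-2}$ such that, for all distinct $z,z'\in S$,
\[
\max_{1\le j\le d-1}\bigl\|\lambda_j\langle z,z-z'\rangle\bigr\|\ge\frac{2|z-z'|_1}b.
\]
\end{lemma}

\begin{proof}
Put $R=b/(4\sqrt n)$, $r_j=R^{1-2^{-j}}$ and $\lambda_j=r_j^{-2}$. Thus $r_0=1$ and $r_j^2=Rr_{j-1}$. The cube $[0,r_{d-1}/\sqrt n)^n$ contains at least $(b^{1-\eta}/(4n))^n$ integer points, and their squared lengths are integers in $[0,b^2)$. Let $S$ consist of those with the most frequent length.

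Let $z,z'\in S$ be distinct and put $t=z-z'$. Since $|z|=|z'|$, we have $2\langle z,t\rangle=|t|^2$. Since $r_0\le|t|<r_{d-1}$, there is a $j$ with $r_{j-1}\le|t|<r_j$. For this $j$,
\[
\frac12>\lambda_j\langle z,t\rangle=\frac{|t|^2}{2r_j^2}=\frac{|t|^2}{2Rr_{j-1}}\ge\frac{|t|}{2R}=\frac{2\sqrt n\,|t|}b\ge\frac{2|t|_1}b.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix an integer $n\ge(d+1)/\eps$. We may assume that $q\ge2^n$. Put $b=\lfloor q^{1/n}\rfloor$, take $S$ and the $\lambda_j$ from Lemma~\ref{lem:sphere}, and let $I$ be the set of integers in $[0,q/b)$. Define
\[
P:=I^{d-1}\times\phi(S)\subset\F_q^d.
\]
Since $q^{1/n}/2\le b\le q^{1/n}$, we have
\begin{equation}\label{eq:size}
|P|\ge(q/b)^{d-1}(4n)^{-n}b^{(1-\eta)n-2}\ge(8n)^{-n}q^{d-\eta-(d+1)/n}.
\end{equation}

Fix $(x,\phi(z))\in P$, and let $v_j$ be given by Lemma~\ref{lem:digits} with $\xi=\lambda_jz$. Suppose that the line through $(x,\phi(z))$ with direction $(v_1,\dots,v_{d-1},1)$ contains another point $(x',\phi(z'))$ of $P$. Then $t:=z-z'$ is nonzero, and $x_j-x_j'\equiv v_j\phi(t)\pmod q$ for every $j$. By the two lemmas, some $j$ satisfies
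\begin{equation}\label{eq:far}
\Bigl\|\frac{v_j\phi(t)}q\Bigr\|\ge\frac{2|t|_1}b-\frac{|t|_1}b\ge\frac1b.
\end{equation}
This contradicts $|x_j-x'_j|<q/b$. Hence $P$ has a tangent at each of its points.
\end{proof}

\section{Passing to prime powers}\label{sec:power}

For $q=p^s$, we expand each of the $s$ coordinates over $\F_p$ in base $b$. We use the trace $\Tr:\F_q\to\F_p$, with values represented by $0,\dots,p-1$.

\begin{proof}[Proof of Theorem~\ref{thm:power}]
Let $n=ms$ be the least multiple of $s$ with $n\ge(d+1)/\eps$. Either $n=s$ or $n<2(d+1)/\eps$. In both cases $(8n)^{-n}\gg_{d,\eps}(8s)^{-s}$, and we may assume that $q\ge2^n$. Put $b=\lfloor q^{1/n}\rfloor$, so that $b^m\le p$.

Fix a basis $\omega_1,\dots,\omega_s$ of $\F_q$ over $\F_p$. Split each $t\in\Z^n$ into blocks $t^{(1)},\dots,t^{(s)}\in\Z^m$, and define
\[
\Phi(t):=\sum_{k=1}^s\phi(t^{(k)})\,\omega_k,\qquad I:=\{x\in\F_q:\Tr(x)<p/b\}.
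\]
The map $\Phi$ is additive and is injective on $\{0,\dots,b-1\}^n$, and $|I|\ge q/b$. So, with $S$ and the $\lambda_j$ from Lemma~\ref{lem:sphere}, the set $P:=I^{d-1}\times\Phi(S)$ satisfies \eqref{eq:size}.

Given $\xi\in\R^n$, apply Lemma~\ref{lem:digits} with modulus $p$ to each block of $\xi$, obtaining $u_1,\dots,u_s$. The trace form is nondegenerate, so some $v\in\F_q$ has $\Tr(v\omega_k)=u_k$ for all $k$. Adding the $s$ estimates gives
\[
\Bigl\|\frac{\Tr(v\Phi(t))}p-\langle\xi,t\rangle\Bigr\|\le\frac{|t|_1}b\qquad\text{for all }t\in\Z^n.
\]
For $z\in S$, let $v_j$ be the element obtained in this way from $\xi=\lambda_jz$. As in \eqref{eq:far}, for each $z'\in S\setminus\{z\}$ some $j$ satisfies $\|\Tr(v_j\Phi(z-z'))/p\|\ge1/b$, and so $v_j\Phi(z-z')\notin I-I$. Thus $(v_1,\dots,v_{d-1},1)$ is a tangent direction at every point $(x,\Phi(z))$ of $P$.
\end{proof}

\section{Nikodym sets and blocking sets from products}\label{sec:nik}

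The second half of the next proof is the duality argument of \cite[Proposition 1.12]{HPVZ}.

\begin{proof}[Proof of Corollary~\ref{cor:nik}]
The set $P$ of Section~\ref{sec:power} has the form $A_1\times\dots\times A_d$. (For the boundedly many $q$ excluded there, let $P$ be a single point.) We claim that each $w\in\F_q^d$ lies on a line $\ell_w$ with $\ell_w\cap P\subset\{w\}$. If $w\in P$, take its tangent. Otherwise $w_i\notin A_i$ for some $i$, and any line through $w$ inside the hyperplane $x_i=w_i$ will do. Hence $\F_q^d\setminus P$ is a Nikodym set.

Now let $d=2$. The projective closures of the lines $\ell_w$, together with the line at infinity, cover $\PG(2,q)$. Each of them contains at most one point of $P$, so a minimal subcover has at least $|P|$ lines. Its dual is a minimal blocking set.
\end{proof}

\section{Separated configurations over the reals}\label{sec:real}

Inequality \eqref{eq:far} says that a real line with slopes $v_j/q$ keeps away from the integer points at the other heights in $\phi(S)$. Its proof did not use that $q$ is prime.

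\begin{proof}[Proof of Theorem~\ref{thm:real}]
Fix an integer $n\ge(d+2)/\eps$. We may assume that $\delta$ is small in terms of $n$. Let $b$ be the largest integer with $2b^{n+1}\le1/\delta$, and put $q=b^n$. With $S$ and the $\lambda_j$ from Lemma~\ref{lem:sphere}, define
\[
P:=\{0,\dots,q-1\}^{d-1}\times\phi(S)\subset[0,q]^d.
\]
Then $|P|\gg_n b^{(d-\eta)n-2}\gg_{d,n}(1/\delta)^{d-\eta-\eps}$. Through $p=(x,\phi(z))\in P$ draw the line with direction $(\theta,1)$, where $\theta_j=v_j/q\in[0,1)$ and $v_j$ is given by Lemma~\ref{lem:digits} with $\xi=\lambda_jz$.

Let $p'=(x',\phi(z'))$ be another point of $P$. For $\mu\in\R$, the vector $w=p'-p-\mu(\theta,1)$ satisfies
\[
w_j-\theta_jw_d=x_j'-x_j+\theta_j\phi(z-z')\qquad(1\le j\le d-1).
\]
For some $j$ the right side has absolute value at least $1/b$. This follows from \eqref{eq:far} if $z\ne z'$, and from $x\ne x'$ otherwise. Hence $\max_i|w_i|\ge1/(2b)$. Scaling by $1/q$ gives a configuration in $[0,1]^d$ with separation at least $1/(2bq)\ge\delta$.
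\end{proof}

\section{Concluding remarks}

\subsection*{The error term}
The bound \eqref{eq:size} holds for every $n$ with $2^n\le q$. Taking $n$ near $\sqrt{\log q/\log\log q}$ gives, for all large primes $q$,
\[
\IM(d,q)\ge q^{d-2^{1-d}}\exp\bigl(-O(d\sqrt{\log q\log\log q})\bigr).
\]
We do not know whether $\IM(2,q)=o(q^{3/2})$ along the primes.

\subsection*{Spread families of lines}
Chao and Yu \cite[Theorem 1.2]{CY} proved their conjectured bound for matchings whose lines are \emph{algebraically spread}. Roughly, such lines lie on no hypersurface of unexpectedly small degree. Our lines are far from spread. For $d=3$ and fixed $n$, the digits defining $v_2$ are at most $b/r_2\ll_n b^{1/4}$, so $v_2$ takes $O_n(q^{1/4})$ values. All the lines therefore lie in $O_n(q^{5/4})$ planes, whereas a surface containing a spread family of $q^{11/4}$ lines has degree $\gg q^{11/8}$.

\subsection*{The true exponent}
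This paper proves no upper bounds. Theorem~\ref{thm:main} has the right exponent for $d=2$, which suggests the following question.

\begin{question}
For fixed $d\ge3$, is $\IM(d,q)\le q^{d-2^{1-d}+o(1)}$?
\end{question}

\end{document}
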